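\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\roman*)}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\vv{\mathbf v}
\def\w{\mathbf w}
\def\ee{\mathbf e}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\KK{\mathbb K}
\def\FF{\mathbb F}
\newcommand{\tp}{{\scriptscriptstyle\mathsf T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Spatial central configurations of six bodies]{Low rank geometry in celestial mechanics: generic finiteness of spatial central configurations of six bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

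\begin{abstract}
Central configurations govern the self-similar motions and the collisions of the Newtonian $n$-body problem. A conjecture of Chazy and Wintner asserts that, for given positive masses, they are finite in number up to similarity. For configurations that span three-dimensional space, finiteness for generic masses has been known only up to five bodies. In this paper, we settle the case of six bodies. We describe these configurations by symmetric matrices of rank at most two, and show that every way in which the resulting variety can reach infinity forces an algebraic relation among the masses. We prove that: (1) six algebraically independent positive masses have finitely many non-planar central configurations; (2) the same holds for all positive masses outside an algebraic hypersurface; (3) for these masses, the number of spatial central configurations has an explicit bound. The proof uses no computer calculation.
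\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Central configurations occupy a basic place in celestial mechanics. They are the shapes that a system of gravitating bodies can keep while it moves, and the shapes that it approaches at a total collision \cite{Chazy,Wintner}. Given masses $m_1,\dots,m_n>0$, distinct points $\x_1,\dots,\x_n\in\RR^d$ with center of mass $\mathbf c$ form a \emph{central configuration} if, for some $\lambda>0$,
\begin{equation}\label{eq:cc}
\sum_{j\ne i}\frac{m_j(\x_j-\x_i)}{r_{ij}^3}=-\lambda(\x_i-\mathbf c),\qquad i=1,\dots,n.
\end{equation}
Here $r_{ij}$ is the distance between $\x_i$ and $\x_j$. We call the configuration \emph{non-planar} if its affine span has dimension at least three, and \emph{spatial} if this dimension is exactly three. The Chazy--Wintner conjecture states that \eqref{eq:cc} has finitely many solutions up to similarity. Its planar case is Smale's sixth problem \cite{Smale}. The statement fails if a negative mass is allowed \cite{Roberts}, and much of the work on it concerns \emph{generic finiteness}, that is, finiteness for all masses outside a proper algebraic subset.

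On a line, there are exactly $n!/2$ solutions \cite{Moulton}. In the plane, Hampton and Moeckel \cite{HM} proved finiteness for four bodies. Albouy and Kaloshin \cite{AK} proved it for five bodies outside a set of masses of codimension two, and Jensen and Leykin \cite{JL} gave a tropical proof of generic finiteness in that case. The recent preprints \cite{Tomar,CT5,LL} treat five bodies in the plane for all positive masses. Partial results for six bodies in the plane are in \cite{CC,CT6}.

Less is known in space. The only spatial central configuration of four bodies is the regular tetrahedron. In 2001, Moeckel \cite{Moeckel} proved generic finiteness for $n$ bodies spanning dimension $n-2$, which covers five bodies in space. Hampton and Jensen \cite{HJ} made the exceptional masses for five bodies explicit, and Dias \cite{Dias} extended Moeckel's theorem to other potentials. Moeckel's argument rests on Dziobek's observation \cite{Dziobek} that, in dimension $n-2$, the suitably normalized numbers $r_{ij}^{-3}-1$ are entries of a matrix of rank one. For six bodies in space this rank can be two, and the argument no longer applies. Six equal masses have been treated with computer assistance \cite{MZ}. To our knowledge, generic finiteness for six bodies in space has remained open.

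We solve this problem here. Counting up to similarity, we prove the following.
\begin{enumerate}
\item Six positive masses that are algebraically independent over $\QQ$ have finitely many non-planar central configurations (Theorem~\ref{thm:independent}).
\item The same is true for all positive masses outside the zero set of one nonzero polynomial (Theorem~\ref{thm:generic}).
\item For these masses there are at most $4\cdot 7^{32}$ spatial central configurations (Corollary~\ref{cor:bound}).
\end{enumerate}

Our use of an incidence set follows the work of Ye and Hu \cite{YH} on low rank tensor approximation. They parametrize a low rank variety by factor vectors and form the incidence variety of data and critical points. They sort the degenerate points according to which terms vanish and which vectors are parallel, and show that no such stratum lies over generic data. Our argument resembles theirs, with the masses as data, a matrix of rank two as the low rank object, and the strata placed at infinity. The key result is Proposition~\ref{prop:location}, which shows that no stratum is reached for generic masses.

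Several other ingredients are borrowed. Dimension counts over the space of masses appear in \cite{Moeckel}. The matrix form of \eqref{eq:cc} is developed in \cite{AC}, and its rank two case goes back to Williams' study of five bodies in the plane \cite{Williams}. Puiseux series solutions are used as in \cite{HM,HJ}. Finally, Proposition~\ref{prop:values} refines the fact, exploited in \cite{AK}, that the potential takes finitely many values on normalized central configurations. For generic masses, the refinement supplies six constants in place of one.

Section~\ref{sec:prelim} collects the background. Section~\ref{sec:model} sets up the rank two model, and Section~\ref{sec:limit} studies the algebraic systems that describe its behaviour at infinity. The finiteness theorems are proved in Section~\ref{sec:finite}. Section~\ref{sec:conclusion} discusses their scope.

\section{Preliminaries}\label{sec:prelim}
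From now on $n=6$, $m=(m_1,\dots,m_6)$ has positive entries, and $M=\sum_i m_i$. We call $m$ \emph{independent} if its entries are algebraically independent over $\QQ$. Independent mass vectors are dense.

\subsection{Basics of central configurations}
Six points span at most five dimensions, so we may take $d=5$. A central configuration is \emph{normalized} if $\lambda=M$, which can be arranged by a unique dilation. Equation \eqref{eq:cc} then reads
\begin{equation}\label{eq:normalized}
\sum_{j\ne i}m_j(r_{ij}^{-3}-1)(\x_j-\x_i)=0,\qquad i=1,\dots,6.
\end{equation}
Similarity classes of central configurations correspond bijectively to the distance vectors $(r_{ij})$ of solutions of \eqref{eq:normalized}. These solutions are the critical points in $\x$ of
\[
F(\x,m)=\sum_{i<j}m_im_j\Big(\frac1{r_{ij}}+\frac{r_{ij}^2}2\Big).
\]
We put
\[
V_i(\x,m)=\frac{\partial F}{\partial m_i}=\sum_{j\ne i}m_j\Big(\frac1{r_{ij}}+\frac{r_{ij}^2}2\Big).
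\]
A vector $V\in\RR^6$ is \emph{admissible} if the number $u=\frac12\sum_i m_iV_i$ satisfies
\begin{equation}\label{eq:admissible}
u>m_kV_k>0\qquad\text{for all }k.
\end{equation}
The vector $V(\x,m)$ of any real configuration is admissible, because $u=F$ and $u-m_kV_k$ is the sum of the terms of $F$ that do not involve body $k$.

\subsection{Basics of real algebraic geometry}
We need the following standard facts.
\begin{lemma}[\cite{BCR,Milnor}]\label{lem:real}
\leavevmode
\begin{enumerate}
\item The image of a semi-algebraic set under a semi-algebraic map is semi-algebraic, and so is the set of points over which the fiber is infinite.
\item A countable semi-algebraic set is finite. A semi-algebraic subset of $\RR^N$ with empty interior lies in the zero set of a nonzero polynomial.
\item A subset of $\RR^N$ defined by polynomial equations of degree at most $k$ has at most $k(2k-1)^{N-1}$ connected components.
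\end{enumerate}
\end{lemma}

\subsection{Basics of Puiseux series}
Let $\KK$ be the field of complex Puiseux series in a variable $\varepsilon$. It is algebraically closed. It carries the non-archimedean absolute value $|a|=2^{-\operatorname{ord}a}$, for which every nonzero complex number has absolute value one. The \emph{reduction} of a series $a$ with $|a|\le1$ is its constant term. For vectors and matrices over $\KK$, the norm $\|\cdot\|$ is the largest absolute value of an entry, and reduction is taken entrywise.

\begin{lemma}[Unbounded Points]\label{lem:puiseux}
If a regular function $g$ on a complex affine variety $X$ takes infinitely many values, then $X$ has a point over $\KK$ at which $|g|>1$.
\end{lemma}
\begin{proof}
No nonzero polynomial in $g$ vanishes on $X$. Hence the finitely generated $\KK$-algebra $\CC[X]\otimes_{\CC[g]}\KK$, where $g\mapsto\varepsilon^{-1}$, is nonzero. The Nullstellensatz gives the required point.
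\end{proof}

On $\CC^2$ and $\KK^2$ we use the symmetric bilinear form $\ip{(p,q)}{(p',q')}=pp'+qq'$. A line $L$ through the origin is \emph{isotropic} if $L=L^\perp$.

\section{The Rank Two Model}\label{sec:model}
\subsection{The incidence set}
The pairs $(\x,m)$ satisfying \eqref{eq:normalized} form the incidence set of our problem. On this set $dF=\sum_iV_i\,dm_i$. This familiar envelope formula has the following consequence.

\begin{proposition}[Finitely Many Values]\label{prop:values}
If $m$ is independent, then $V(\x,m)$ takes finitely many values on the normalized central configurations with masses $m$.
\end{proposition}
\begin{proof}
Fix such a configuration. Let $\mathbb E\subset\RR$ be the field generated by the masses, the coordinates of the $\x_i$ and the distances $r_{ij}$. Any derivation $\delta$ of $\mathbb E$ obeys the chain rule for $F$. Since $\nabla_\x F=0$, we get $\delta F=\sum_iV_i\,\delta m_i$. Thus every derivation of $\mathbb E$ over $\QQ(m)$ kills $F$, so $F$ is algebraic over $\QQ(m)$.

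Now extend the derivation $\partial/\partial m_i$ of $\QQ(m)$ to a derivation $\delta_i$ of $\mathbb E$. Differentiating the minimal polynomial of $F$ shows that $V_i=\delta_iF$ lies in $\QQ(m,F)$. Hence every $V_i$ is algebraic over $\QQ(m)$. The set of values of $V$ is therefore countable. It is also semi-algebraic, so it is finite.
\end{proof}

\subsection{Parametrization by factor vectors}
For an admissible $V$, let $X(m,V)$ be the complex affine variety with coordinates $\rho_{ij}=\rho_{ji}\in\CC^*$ for $i\neq j$ and $\y_1,\dots,\y_6,\vv\in\CC^2$, defined by
\begin{align}
\rho_{ij}^3&=1+\ip{\y_i}{\y_j}&&(i\ne j),\label{eq:E1}\\
\textstyle\sum_jm_j\y_j&=0,\label{eq:E2}\\
\textstyle\sum_jm_jD_{ij}\y_j&=\vv&&(1\le i\le6),\label{eq:E3}\\
\textstyle\sum_{j\ne i}m_j(\rho_{ij}+\frac12D_{ij})&=V_i&&(1\le i\le6).\label{eq:E4}
\end{align}
Here and below $D_{ij}=\rho_{ij}^{-2}$ for $i\ne j$, and $D_{ii}=0$.

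\begin{proposition}[Parametrization]\label{prop:param}
If $\x$ is a normalized non-planar central configuration, then the numbers $\rho_{ij}=1/r_{ij}$ extend to a point of $X(m,V(\x,m))$.
\end{proposition}
\begin{proof}
Put $s_{ij}=r_{ij}^{-3}-1$ for $i\ne j$, and define $s_{ii}$ by $\sum_jm_js_{ij}=0$. By \eqref{eq:normalized}, every vector $w$ in the column space of the symmetric matrix $S=(s_{ij})$ satisfies
\[
\sum_jm_jw_j=0,\qquad\sum_jm_jw_j\x_j=0.
\]
At least four of these linear conditions are independent, so $S$ has rank at most two. For such $w$, the number $\sum_jm_jr_{ij}^2w_j=\sum_jm_j(\x_j\cdot\x_j)w_j$ does not depend on $i$. Write $S=pp^\tp+qq^\tp$ with $p,q$ in the complex column space of $S$, and take $\y_i=(p_i,q_i)$. Then \eqref{eq:E1}--\eqref{eq:E3} hold for a suitable $\vv$, and \eqref{eq:E4} is the definition of $V$.
\end{proof}

For a point of $X(m,V)$ over $\CC$ or $\KK$, we define
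\[
U_i=\sum_{j\ne i}m_j\rho_{ij},\qquad h_i=\sum_jm_jD_{ij},\qquad z_i=\ip{\vv}{\y_i}.
\]
\begin{lemma}[Identities]\label{lem:identities}
With $\w=m_5\y_5+m_6\y_6$, every such point satisfies
\begin{gather}
h_i=2V_i-2U_i,\qquad z_i=3U_i-2V_i=V_i-\tfrac32h_i,\label{eq:z}\\
\sum_{i<j}m_im_jD_{ij}=\tfrac23u,\label{eq:inertia}\\
m_5m_6D_{56}-\sum_{i<j\le4}m_im_jD_{ij}=m_5h_5+m_6h_6-\tfrac23u,\label{eq:split}\\
\sum_im_ih_i\y_i=M\vv,\label{eq:moment}\\
\sum_{i,j\le4}m_im_jD_{ij}\,\y_i\otimes\y_j
=m_5m_6D_{56}(\y_5\otimes\y_6+\y_6\otimes\y_5)-\w\otimes\vv-\vv\otimes\w.\label{eq:tensor}
\end{gather}
\end{lemma}
\begin{proof}
Pairing \eqref{eq:E3} with $\y_i$ and using \eqref{eq:E1} gives $z_i=U_i-h_i$. Together with \eqref{eq:E4}, this gives \eqref{eq:z}. By \eqref{eq:E2} we have $\sum_im_iz_i=0$, which is \eqref{eq:inertia}. Equation \eqref{eq:split} is a rearrangement of \eqref{eq:inertia}. Summing \eqref{eq:E3} with weights $m_i$ gives \eqref{eq:moment}. Finally, \eqref{eq:E2} and \eqref{eq:E3} give
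\[
\sum_{i\le4}\sum_{j\le6}m_im_jD_{ij}\,\y_i\otimes\y_j=-\w\otimes\vv,\qquad
\sum_{i\le6}\sum_{j\ge5}m_im_jD_{ij}\,\y_i\otimes\y_j=\vv\otimes\w,
\]
and their difference is \eqref{eq:tensor}.
\end{proof}

\section{Limit Systems}\label{sec:limit}
In this section $m$ is independent and all other quantities are complex numbers. We introduce the systems that will describe the leading terms of an unbounded point of $X(m,V)$, and exclude a list of their strata.

\subsection{Basic properties}
Let $B\subseteq\{1,\dots,6\}$ be nonempty. Given $\rho_{ij}=\rho_{ji}\in\CC$ for distinct $i,j\in B$, put
\[
U_i=\sum_{j\ne i}m_j\rho_{ij},\qquad t_{ij}=m_im_j\rho_{ij}.
\]
All indices in this section run over $B$.

\begin{definition}[Limit System]
A limit system of rank one on $B$ consists of such $\rho_{ij}$ and nonzero numbers $p_i$ with
\[
\rho_{ij}^3=p_ip_j,\qquad\sum_im_ip_i=\sum_im_iU_i=\sum_im_iU_ip_i=0.
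\]
A limit system of rank two on $B$ consists of such $\rho_{ij}$, nonzero vectors $\y_i$ spanning $\CC^2$, and $\vv\in\CC^2$ with
\[
\rho_{ij}^3=\ip{\y_i}{\y_j},\qquad3U_i=\ip{\vv}{\y_i},\qquad\sum_im_i\y_i=\sum_im_iU_i\y_i=0.
\]
\end{definition}

Let $S$ be the matrix with entries $s_{ij}=p_ip_j$ or $s_{ij}=\ip{\y_i}{\y_j}$, diagonal included. In both ranks, $S$ has no zero row and
\begin{equation}\label{eq:basic}
\sum_js_{ij}m_j=0,\qquad\sum_js_{ij}m_jU_j=0,\qquad2\sum_{i<j}t_{ij}=\sum_im_iU_i=0.
\end{equation}
The first equation shows that the $t_{ij}$ do not all vanish. We may \emph{rescale} a limit system by multiplying $\y$ (or $p$), $\rho$ and $\vv$ by $\sigma^3$, $\sigma^2$ and $\sigma^{-1}$, for any $\sigma\in\CC^*$.

\begin{lemma}\label{lem:ratios}
Let $A$ be nonempty and let $p_i\neq0$ for $i\in A$. If all ratios of the numbers $m_i^3p_i$ are algebraic, then $\sum_{i\in A}m_ip_i\ne0$.
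\end{lemma}
\begin{proof}
Otherwise the numbers $m_i^{-2}$ would be linearly dependent over $\overline\QQ$.
\end{proof}

\begin{proposition}[Small Supports]\label{prop:small}
Every limit system has $|B|\ge4$.
\end{proposition}
\begin{proof}
By \eqref{eq:basic}, $|B|\ge3$. Suppose that $B=\{1,2,3\}$ and put $(a,b,c)=(t_{23},t_{13},t_{12})$. Then $a+b+c=0$ and $(m_1U_1,m_2U_2,m_3U_3)=-(a,b,c)$.

In rank two, $\sum m_i\y_i=0$ is the only linear relation among the $\y_i$ up to a factor. So the $U_i$ are equal, hence zero, and $a=b=c=0$. This is impossible.

In rank one, $m_1^3p_1a^3=m_2^3p_2b^3=m_3^3p_3c^3\ne0$. The equations $\sum m_ip_i=\sum m_iU_ip_i=0$ become
\[
\frac{b^3c^3}{m_1^2}+\frac{c^3a^3}{m_2^2}+\frac{a^3b^3}{m_3^2}=0,\qquad
\frac{b^2c^2}{m_1^3}+\frac{c^2a^2}{m_2^3}+\frac{a^2b^2}{m_3^3}=0.
\]
With $c=-a-b$ these are binary forms, and their resultant is a polynomial over $\QQ$ in the $m_i^{-1}$. It vanishes at independent masses, so it vanishes identically. For unit masses, however, the two forms are $e^3+3(abc)^2$ and $e^2$, where $e=ab+bc+ca$. Their only common zero is $a=b=c=0$, a contradiction.
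\end{proof}

\subsection{Limit systems on four bodies}
Let $B=\{1,2,3,4\}$. If $U=0$, the equations $\sum_{j\neq i}t_{ij}=0$ give
\begin{equation}\label{eq:abc}
t_{12}=t_{34}=a,\qquad t_{13}=t_{24}=b,\qquad t_{14}=t_{23}=c,\qquad a+b+c=0
\end{equation}
for some $(a,b,c)\ne0$.

\begin{lemma}\label{lem:four-one}
In a limit system of rank one on four bodies, $U$ and $p$ are linearly independent.
\end{lemma}
\begin{proof}
Suppose that $U=\lambda p$. Choose $g_i$ with $g_i^3=m_i^3p_i$, and rescale so that $g_1=1$. Then $t_{ij}=\zeta_{ij}g_ig_j$ with $\zeta_{ij}^3=1$.

If $\lambda=0$, then \eqref{eq:abc} gives $a^6=b^6=c^6\ne0$. All ratios of the $t_{ij}$, and hence all $g_i$, are algebraic. This contradicts Lemma~\ref{lem:ratios}.

If $\lambda\ne0$, then $\sum_{j\neq i}t_{ij}=\lambda g_i^3/m_i^2$. So the three independent ratios $m_i^2/m_1^2$ lie in $\overline\QQ(g_2,g_3,g_4)$. This field has transcendence degree at most two, because $\sum_{i<j}\zeta_{ij}g_ig_j=0$. This is again a contradiction.
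\end{proof}

\begin{lemma}\label{lem:four-null}
If a limit system of either rank on four bodies has $U\ne0$ and $\sum_im_iU_i^2=0$, then no $U_i$ vanishes.
\end{lemma}
\begin{proof}
Suppose that $U_4=0$. Let $\FF$ be the algebraic closure of $\QQ(m_1,m_2,m_3)$ in $\CC$. The equations $\sum_{i\le3}m_ie_i=\sum_{i\le3}m_ie_i^2=0$ define two non-real points of the projective plane. So $U$ is a multiple of a vector $e=(e_1,e_2,e_3,0)$ over $\FF$. A non-real point satisfies no second independent real linear equation. Hence
\begin{equation}\label{eq:e}
e_1,e_2,e_3\text{ are distinct and nonzero, and }e_1+e_2+e_3\ne0.
\end{equation}
Put $\mu=(m_1+m_2+m_3)/m_4$ and $f=(1,1,1,-\mu)$. By \eqref{eq:basic}, the columns of $S$ lie in the span of $e$ and $f$. Thus $S=c_1ee^\tp+c_2(ef^\tp+fe^\tp)+c_3ff^\tp$. For $i,j\le3$ this reads
\[
s_{ij}=c_1e_ie_j+c_2(e_i+e_j)+c_3,\qquad s_{i4}=-\mu(c_2e_i+c_3).
\]
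The fourth row of $S$ is nonzero, so $(c_2,c_3)\ne0$.

If three numbers have sum zero, their cubes $X_1,X_2,X_3$ satisfy
\begin{equation}\label{eq:cubes}
(X_1+X_2+X_3)^3=27X_1X_2X_3.
\end{equation}
Since $t_{14}+t_{24}+t_{34}=0$, this holds for $X_i=m_i^3(c_2e_i+c_3)$. It is a cubic equation in $(c_2,c_3)$ over $\FF$, in which $c_3^3$ has the nonzero coefficient $(m_1^3+m_2^3+m_3^3)^3-27(m_1m_2m_3)^3$. Therefore $c_2\neq0$, and after rescaling $c_2=1$ and $c_3\in\FF$.

We also have $t_{12}+t_{13}+t_{23}=0$. So \eqref{eq:cubes} holds for the three numbers $m_i^3m_j^3s_{ij}$ with $i<j\le3$, each of degree one in $c_1$. If this were an identity in $c_1$, the three linear polynomials would have a common root. Then the quadratic $x(e_1+e_2+e_3+c_3-x)$ would take the same value at $e_1,e_2,e_3$, contrary to \eqref{eq:e}. Hence $c_1\in\FF$.

It follows that $t_{ij}\in\FF$ for $i,j\le3$, and that $t_{i4}=m_4^{2/3}t_i'$, where $t_i'\in\FF$ satisfies
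\[
(t_i')^3=-(m_1+m_2+m_3)\,m_i^3(e_i+c_3).
\]
The vector $(m_iU_i)_{i\le3}$ is thus the sum of $m_4^{2/3}t'$ and a vector over $\FF$, and it is proportional to $(m_ie_i)_{i\le3}\in\FF^3$. Since $m_4^{2/3}\notin\FF$, the vector $t'$ is itself proportional to $(m_ie_i)_{i\le3}$. So $e_1,e_2,e_3$ are three distinct roots of an equation $\kappa x^3=x+c_3$. This forces $e_1+e_2+e_3=0$, contradicting \eqref{eq:e}.
\end{proof}

\begin{lemma}\label{lem:four-zero}
If a limit system of rank two on four bodies has $U=0$, then $\ip{\y_i}{\y_j}\ne0$ for all $i,j$, including $i=j$, and
\[
\Xi=\sum_{i\ne j}m_im_j\rho_{ij}^{-2}\,\y_i\otimes\y_j\ne0.
\]
\end{lemma}
\begin{proof}
The matrix $\Omega=(m_im_js_{ij})$ has rank two and zero row sums, and $\Omega_{ij}=t_{ij}^3/(m_im_j)^2$ for $i\ne j$. By the matrix-tree theorem,
\[
\Phi=\sum_{\mathcal T}\prod_{ij\in\mathcal T}\Omega_{ij}=0,
\]
where $\mathcal T$ runs over the spanning trees on $B$. We use the notation \eqref{eq:abc}.

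Suppose that one of $a,b,c$ vanishes, say $c$. Then $b=-a\ne0$, and $\Phi=0$ becomes
\[
m_1^2m_2^2+m_3^2m_4^2=m_1^2m_3^2+m_2^2m_4^2,
\]
which is false. So $s_{ij}\ne0$ for $i\ne j$.

Suppose that a diagonal entry vanishes, say $s_{11}$. Then $a^3/m_2^2+b^3/m_3^2+c^3/m_4^2=0$. This cubic does not vanish identically on the line $a+b+c=0$, so after rescaling $a,b,c$ are algebraic over $\QQ(m_2,m_3,m_4)$. But $\Phi$ is a cubic in $m_1^{-2}$ with leading coefficient $(abc)^3/(m_2m_3m_4)^2\ne0$. Thus $m_1$ is algebraic over the other masses, a contradiction.

Finally, suppose that $\Xi=0$. Consider the quadratic form $\sum_{i\ne j}\rho_{ij}^{-2}w_iw_j$ on the three-dimensional space $\sum w_i=0$. It vanishes on the two-dimensional subspace of vectors $(m_i\ip{\ee}{\y_i})_i$, $\ee\in\CC^2$. Hence its determinant $\Psi$ in the basis
\[
(1,1,-1,-1),\qquad(1,-1,1,-1),\qquad(1,-1,-1,1)
\]
is zero. Since $\rho_{ij}^{-2}=(m_im_j)^2/t_{ij}^2$, both $\Phi$ and $(abc)^6\Psi$ are forms in $(a,b,c)$ whose coefficients are Laurent polynomials over $\QQ$ in the masses. Their resultant on the line $a+b+c=0$ vanishes at independent masses, hence also at unit masses.

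For unit masses, the displayed basis diagonalizes both $\Omega$ and the quadratic form. Up to nonzero constants, $\Phi$ and $(abc)^6\Psi$ become
\[
(a^3+b^3)(b^3+c^3)(c^3+a^3)\qquad\text{and}\qquad\prod_{\rm cyclic}(a^2b^2-b^2c^2-c^2a^2).
\]
Up to permutation and scaling, a zero of the first form on our line is $(1,-1,0)$ or $(1,-\zeta,\zeta-1)$, where $\zeta$ is a primitive cube root of unity. At these points $(a^2b^2,b^2c^2,c^2a^2)$ equals $(1,0,0)$ or $(\zeta^2,-3,-3\zeta)$. No signed sum of either triple is zero, since $3\pm3\zeta$ has modulus at least three. So the resultant does not vanish at unit masses, a contradiction.
\end{proof}

\subsection{Limit systems with orthogonal directions}
In a limit system of rank two, we call $i\in B$ \emph{free} if $\rho_{ij}\ne0$ for all $j\ne i$ and
\begin{equation}\label{eq:free}
\sum_{j\ne i}m_j\rho_{ij}^{-2}\y_j=\vv.
\end{equation}
Pairing \eqref{eq:free} with $\y_i$ gives $U_i=3U_i$. So a free body has $U_i=0$.

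\begin{proposition}[Excluded Patterns]\label{prop:patterns}
Consider a limit system of rank two and a line $L\subset\CC^2$ through the origin. Put
\[
A=\{i:\y_i\in L\},\qquad C=\{i:\y_i\notin L\cup L^\perp\}.
\]
None of the following can occur:
\begin{enumerate}
\item $L$ is isotropic, and either $|C|\le1$ or $C$ consists of two free bodies;
\item $L$ is not isotropic, $C$ is empty and $1\le|A|\le3$;
\item $L$ is not isotropic, $1\le|C|\le|A|\le2$ and all bodies of $C$ are free;
\item $L$ is not isotropic, $|B|=5$, $|A|=2$ and $|C|=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We label the bodies so that $C$ is $\{5\}$ or $\{5,6\}$ when it is nonempty.

(i) Let $\ee$ span $L$ and put $b_i=\ip{\ee}{\y_i}$. Then $b_i\ne0$ exactly on $C$. Since the $\y_i$ span $\CC^2$ and $\sum m_ib_i=0$, we must have $|C|=2$ and $m_5b_5=-m_6b_6$. But \eqref{eq:free} gives $m_6\rho_{56}^{-2}b_6=\ip{\ee}{\vv}=m_5\rho_{56}^{-2}b_5$, a contradiction.

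In the other cases, choose orthonormal coordinates in which $L$ is the first axis. Write $\y_i=(p_i,q_i)$ and $\vv=(v_1,v_2)$. Then $p_i\ne0$ exactly on $A\cup C$. For $i\in A$ we have $\rho_{ij}^3=p_ip_j$ and $3U_i=v_1p_i$.

(ii) The numbers $p_i$ and $\rho_{ij}$ with $i,j\in A$ form a limit system of rank one on $A$. This contradicts Proposition~\ref{prop:small}.

(iii) If $A=\{1\}$, then $3t_{15}=v_1m_1p_1=-v_1m_5p_5$. The first component of \eqref{eq:free} at body $5$, multiplied by $m_5p_5$, gives $t_{15}=v_1m_5p_5$. So $t_{15}=0$, which is false.

Now let $A=\{1,2\}$. Choose $g_j$ with $g_j^3=m_j^3p_j$ for $j\in A\cup C$, and rescale so that $g_1=1$. For $i\in A$ and $j\in A\cup C$ with $j\neq i$, we have $t_{ij}=\zeta_{ij}g_ig_j$ with $\zeta_{ij}^3=1$. Moreover,
\begin{equation}\label{eq:radial}
3\Big(t_{12}+\sum_{j\in C}t_{ij}\Big)=v_1m_ip_i,\qquad i=1,2.
\end{equation}
Eliminating $v_1$ gives
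\begin{equation}\label{eq:ratio}
m_2p_2\Big(t_{12}+\sum_{j\in C}t_{1j}\Big)=m_1p_1\Big(t_{12}+\sum_{j\in C}t_{2j}\Big).
\end{equation}
If $|C|=2$, multiply the first components of \eqref{eq:free} at bodies $5$ and $6$ by $m_5p_5$ and $m_6p_6$, and subtract. This gives
\begin{equation}\label{eq:difference}
t_{15}+t_{25}-t_{16}-t_{26}=v_1(m_5p_5-m_6p_6).
\end{equation}

Suppose that $v_1=0$. If $|C|=1$, then $t_{15}=t_{25}=-t_{12}$. If $|C|=2$, then \eqref{eq:radial} and \eqref{eq:difference} give $t_{15}=t_{26}$ and $t_{16}=t_{25}$. So $g_1/g_2$ and $g_5/g_6$ are roots of unity, and $t_{12}=-t_{15}-t_{16}$ shows that $g_2/g_5$ is algebraic. In both cases all $g_j$ are algebraic, contradicting Lemma~\ref{lem:ratios}.

Suppose that $v_1\ne0$. Since $U$ vanishes on $C$, the equation $\sum m_iU_ip_i=0$ gives $m_1p_1^2+m_2p_2^2=0$. Hence $g_2$ lies in the algebraic closure $\FF$ of $\QQ(m_1,m_2)$. Also $m_1p_1\ne m_2p_2$, since equality would force $m_1=-m_2$. Thus \eqref{eq:ratio} is an affine linear equation over $\FF$ for $(g_j)_{j\in C}$ with nonzero constant term. The field $\FF'=\FF(g_j:j\in C)$ therefore has transcendence degree less than $|C|$ over $\FF$. It contains $v_1$, by \eqref{eq:radial}. It also contains $m_jp_j=g_j^3/m_j^2$ for each $j\in C$, by $\sum m_ip_i=0$ and, if $|C|=2$, by \eqref{eq:difference}. So it contains $m_j^2$ for all $j\in C$, contradicting independence.

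(iv) Let $A=\{1,2\}$ and $\y_3,\y_4\in L^\perp$. For $|A|=2$ and $|C|=1$, the proof of (iii) used freeness only through $U_5=0$. So we may assume that $\vv\ne0$. The equation $\sum m_iU_i\y_i=0$ says that the matrix $\sum m_i\y_i\y_i^\tp$ annihilates $\vv$. Its determinant is therefore zero, which means that
\[
\alpha\beta=1,\qquad\text{where}\quad\alpha=\frac{\sum m_ip_i^2}{m_5p_5^2},\quad\beta=\frac{\sum m_iq_i^2}{m_5q_5^2}.
\]
Put $\mu_i=m_i/m_5$, $\ell_i=m_ip_i/(m_5p_5)$, $\gamma_1=t_{12}/t_{25}$ and $\gamma_2=t_{12}/t_{15}$. Then $\ell_i=\gamma_i^3/\mu_i^2$ for $i=1,2$. Equation \eqref{eq:ratio} does not depend on freeness, and we obtain
\begin{equation}\label{eq:three}
\ell_1+\ell_2=-1,\qquad\ell_1(1+\gamma_1^{-1})=\ell_2(1+\gamma_2^{-1}),\qquad\alpha=1+\frac{\ell_1^2}{\mu_1}+\frac{\ell_2^2}{\mu_2}.
\end{equation}
In the variables $(\gamma_1,\gamma_2)$, the first equation is an irreducible cubic and the second is a different cubic. They have finitely many common zeros, so $\alpha$ is algebraic over $\QQ(\mu_1,\mu_2)$. In the same way $\beta$ is algebraic over $\QQ(\mu_3,\mu_4)$. Hence $\alpha=1/\beta$ is an algebraic number.

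Let $\nu=\mu_1/\mu_2$. Extend the $\mu_1$-adic absolute value of $\QQ(\nu)(\mu_1)$ to the algebraic closure of this field, and write $\equiv$ for equality in the residue field. The first and third equations of \eqref{eq:three} give
\[
(1+\nu)\ell_2^2+2\ell_2+1=\ell_1^2+\nu\ell_2^2=(\alpha-1)\mu_1.
\]
So $\ell_1,\ell_2$ are units, $\ell_1^2\equiv-\nu\ell_2^2$ and $\gamma_1\equiv\gamma_2\equiv0$. The cube of the second equation is $\ell_1^2(1+\gamma_1)^3=\nu^2\ell_2^2(1+\gamma_2)^3$, so $\ell_1^2\equiv\nu^2\ell_2^2$. Hence $\nu^2+\nu\equiv0$. This is false, since the absolute value is trivial on $\QQ(\nu)$.
\end{proof}

\section{Finiteness Analysis}\label{sec:finite}
In Subsections~\ref{sec:leading} and~\ref{sec:location}, $m$ is independent and $V$ is admissible. We suppose that $X(m,V)$ has a point over $\KK$ with
\begin{equation}\label{eq:pole}
T=\max_{i\ne j}|\rho_{ij}|>1,
\end{equation}
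and derive a contradiction. Fix $\theta\in\KK$ with $|\theta|^2=T$, and put $R=T^{3/2}$.

\subsection{Leading terms of an unbounded point}\label{sec:leading}
Let $S$ be the $6\times6$ matrix with entries $s_{ij}=\ip{\y_i}{\y_j}$. By \eqref{eq:E1} and \eqref{eq:E2}, $\|S\|=T^3$. We first choose a factorization of $S$ adapted to the absolute value.

The reduction of $S/\theta^6$ is a nonzero symmetric matrix. So there is $a\in\KK^6$ with $\|a\|=1$ and $a^\tp Sa=\theta^6$. Put $p=Sa/\theta^3$. The matrix $S-pp^\tp$ has rank at most one and annihilates $a$, so it equals $qq^\tp$ for some $q$. We have
\[
\|q\|\le\|p\|=R,\qquad a^\tp p=\theta^3,\qquad a^\tp q=0.
\]
Both $p$ and $q$ lie in the column space of $S$. Hence the vectors $(p_i,q_i)$ satisfy \eqref{eq:E1}--\eqref{eq:E3} with the same $\rho_{ij}$ and a suitable $\vv=(v_1,v_2)$. From now on $\y_i=(p_i,q_i)$.

We speak of the \emph{rank two case} if $\|q\|=R$, and of the \emph{rank one case} otherwise. In the rank two case put $\chi=\theta^3$. In the rank one case choose $\chi$ with $|\chi|=\|q\|$ if $q\ne0$, and put $\chi=1$ if $q=0$. Note that $v_2=0$ if $q=0$. Define
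\[
\hat\y_i=(p_i/\theta^3,\ q_i/\chi),\qquad\hat\vv=(v_1/\theta^3,\ v_2/\chi).
\]
Then $\|\hat\y_i\|\le1$, and \eqref{eq:E2}, \eqref{eq:E3} and \eqref{eq:moment} hold for these vectors too. Let $\bar\y_i=(\bar p_i,\bar q_i)$, $\bar\rho_{ij}$ and $\bar U_i$ be the reductions of $\hat\y_i$, $\rho_{ij}/\theta^2$ and $U_i/\theta^2$. Put $B=\{i:\bar p_i\ne0\}$ in the rank one case, and $B=\{i:\bar\y_i\ne0\}$ in the rank two case.

\begin{lemma}[Leading Terms]\label{lem:leading}
The following statements hold.
\begin{enumerate}
\item $\bar U$ lies in the span of $\bar p$ and $\bar q$.
\item In the rank one case, $\bar p$ and $\bar\rho$ form a limit system of rank one on $B$.
\item In the rank two case, $\|\vv\|\le T^{-1/2}$. The data $\bar\y$, $\bar\rho$ and the reduction $\bar\vv$ of $\theta\vv$ form a limit system of rank two on $B$.
\item We have $|h_i|\le T$, with equality exactly when $\bar U_i\ne0$. For $k\notin B$ we have $\bar U_k=0$.
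\item For $i\ne j$ we have $|D_{ij}|\ge T^{-2}$, with equality exactly when $\bar\rho_{ij}\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:E1}, $\bar\rho_{ij}^3$ equals $\bar p_i\bar p_j$ in the rank one case and $\ip{\bar\y_i}{\bar\y_j}$ in the rank two case. So $\bar\rho_{ij}=0$ unless $i,j\in B$. Together with \eqref{eq:z} this proves (iv), and (v) is immediate.

If $q\ne0$, pairing with the reduction of $a$ shows that $\bar p$ and $\bar q$ are linearly independent. Thus in all cases the vector $z=v_1p+v_2q$ has norm $\max(|v_1|R,\,|v_2|\,\|q\|)$. By \eqref{eq:z}, this norm is at most $T$, and $z/\theta^2$ reduces to $3\bar U$. This proves (i) and $|v_1|\le T^{-1/2}$. In the rank two case it also gives $|v_2|\le T^{-1/2}$ and $3\bar U_i=\ip{\bar\vv}{\bar\y_i}$.

By \eqref{eq:E2} and (i), $\sum m_i\bar\y_i=0$ and $\sum m_i\bar U_i=0$. Finally, \eqref{eq:z} and \eqref{eq:moment} show that
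\begin{equation}\label{eq:reduced-moment}
M\hat\vv/\theta^2\quad\text{reduces to}\quad-2\sum_im_i\bar U_i\bar\y_i.
\end{equation}
By the bounds just obtained, the first component of this reduction vanishes, and so does the second in the rank two case. This proves (ii) and (iii).
\end{proof}

In the rank two case we also need the directions of the vectors $\y_k$ with $k\notin B$. Write $\y_i=c_i\ee_i$ with $c_i\in\KK$ and $\|\ee_i\|=1$, and let $\bar\ee_i$ be the reduction of $\ee_i$. We choose the scalars so that proportional vectors $\bar\ee_i$ are equal. Then $|c_i|=R$ for $i\in B$, and $|c_i|<R$ otherwise. Equation \eqref{eq:E3} gives
\begin{equation}\label{eq:balance}
\sum_{j\ne i}m_im_jc_ic_jD_{ij}\,\ee_j=m_ic_i\vv.
\end{equation}
The term with index $j$ has norm $\sigma_{ij}=|c_ic_jD_{ij}|$, which we call the \emph{weight} of the pair $ij$.

\begin{lemma}[Weights]\label{lem:weights}
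In the rank two case, the following statements hold.
\begin{enumerate}
\item The right side of \eqref{eq:balance} has norm at most $T$, and less than $T$ if $i\notin B$.
\item For distinct $i,j\in B$ we have $\sigma_{ij}\ge T$, with equality exactly when $\ip{\bar\ee_i}{\bar\ee_j}\ne0$.
\item If $i\in B$, $k\notin B$, $R|c_k|>1$ and $\ip{\bar\ee_i}{\bar\ee_k}\ne0$, then $\sigma_{ik}<T$.
\item If $i\neq j$ and $|s_{ij}|<1$, then $\sigma_{ij}=|c_ic_j|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (i) and (ii) follow from Lemma~\ref{lem:leading}(iii) and (v). In (iii), \eqref{eq:E1} gives $|\rho_{ik}|^3=R|c_k|$, so $\sigma_{ik}=(R|c_k|)^{1/3}<T$. In (iv), it gives $|\rho_{ij}|=1$.
\end{proof}

\subsection{Exclusion of the strata at infinity}\label{sec:location}
By Proposition~\ref{prop:small}, $|B|\ge4$. We relabel the bodies so that $B=\{1,\dots,|B|\}$.

\subsubsection{The case $|B|=4$}
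\begin{lemma}\label{lem:case1}
It is impossible that $|B|=4$ and $\bar U\ne0$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:claim}
\bar\y_5=\bar\y_6=0,\qquad\bar\y_1,\dots,\bar\y_4\text{ span }\CC^2,\qquad\|\hat\vv\|<T.
\end{equation}
This is clear in the rank two case. In the rank one case, $\bar U$ and $\bar p$ are linearly independent by Lemma~\ref{lem:four-one}. By Lemma~\ref{lem:leading}(i), they span the same plane as $\bar p$ and $\bar q$, which gives the first two assertions. In this case $|D_{ij}|=T^{-2}$ for distinct $i,j\in B$. Since $|h_5|,|h_6|<T$, equation \eqref{eq:split} gives $|D_{56}|<T$. Summing \eqref{eq:E3} over $i\in B$ with weights $m_i$, we find
\[
\Big(\sum_{i\in B}m_i\Big)\hat\vv=\sum_{i,j\in B}m_im_jD_{ij}\hat\y_j+\sum_{k=5,6}(m_kh_k-m_5m_6D_{56})\hat\y_k.
\]
Every term on the right has norm less than $T$, and \eqref{eq:claim} follows.

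The four vectors $(1,\bar\y_i)$, $i\in B$, span $\CC^3$, because the $\bar\y_i$ span $\CC^2$ and $\sum_{i\in B}m_i\bar\y_i=0$. So they satisfy exactly one linear relation up to a factor. By \eqref{eq:reduced-moment} and \eqref{eq:claim}, this relation is
\begin{equation}\label{eq:relation}
\sum_{i\in B}m_i\bar U_i\,(1,\bar\y_i)=0.
\end{equation}
By Lemma~\ref{lem:leading}(i), it implies $\sum m_i\bar U_i^2=0$. Lemma~\ref{lem:four-null} then shows that all four coefficients in \eqref{eq:relation} are nonzero.

Let $\Delta=\max|D_{ij}|$. Since $\bar U\ne0$, some $|h_i|$ equals $T$, so $\Delta\ge T$. Divide the matrix $D$ by an entry of absolute value $\Delta$, and let $\bar D\ne0$ be the reduction. By \eqref{eq:E3} and \eqref{eq:claim},
\begin{equation}\label{eq:Dbar}
\sum_{j\in B}m_j\bar D_{ij}\bar\y_j=0,\qquad i=1,\dots,6.
\end{equation}

We claim that $\bar D_{ij}=0$ for $i,j\in B$. By Lemma~\ref{lem:leading}(v), such an entry can be nonzero only in the rank two case, and only if $\ip{\bar\y_i}{\bar\y_j}=0$. If $\bar D_{ij}\ne0$, then \eqref{eq:Dbar} provides $j'\in B\setminus\{j\}$ and $i'\in B\setminus\{i\}$ with $\bar D_{ij'}\ne0$ and $\bar D_{i'j}\ne0$. Let $L$ be the line spanned by $\bar\y_i$. Then $\bar\y_i,\bar\y_{i'}\in L$ and $\bar\y_j,\bar\y_{j'}\in L^\perp$. If $L$ is isotropic, it contains at least three of the four vectors, contrary to Proposition~\ref{prop:patterns}(i). Otherwise each of $L$ and $L^\perp$ contains two of them, contrary to Proposition~\ref{prop:patterns}(ii). This proves the claim.

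Now \eqref{eq:split} gives $\bar D_{56}=0$. Hence $(\bar D_{ik})_{i\in B}\ne0$ for some $k\in\{5,6\}$. From $|h_k|<\Delta$ and \eqref{eq:Dbar} we get $\sum_{i\in B}m_i\bar D_{ik}(1,\bar\y_i)=0$. This relation is a nonzero multiple of \eqref{eq:relation}. So $|D_{ik}|=\Delta>1$ for every $i\in B$, and therefore
\[
|1+\ip{\y_i}{\y_k}|<1,\qquad i\in B.
\]
The expression $1+\ip{\y_i}{\y_k}$ is the value at $(1,\hat\y_i)$ of a linear form on $\KK^3$ whose coefficient vector has norm at least one. Divide this form by its largest coefficient and reduce. We obtain a nonzero linear form on $\CC^3$ that vanishes on all four vectors $(1,\bar\y_i)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:case2}
It is impossible that $|B|=4$ and $\bar U=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:four-one} we are in the rank two case. Divide \eqref{eq:tensor} by $\theta^2$. By Lemma~\ref{lem:four-zero}, the left side reduces to a nonzero tensor $\Xi$, whose trace is $\sum m_i\bar U_i=0$. The terms containing $\w$ reduce to zero, because $\|\w\|<R$ and $\|\vv\|\le T^{-1/2}$. Hence $\sigma_{56}=T$, and $\Xi$ is a nonzero multiple of $\bar\ee_5\otimes\bar\ee_6+\bar\ee_6\otimes\bar\ee_5$. Taking traces gives $\ip{\bar\ee_5}{\bar\ee_6}=0$.

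Since $\sigma_{56}>1$, Lemma~\ref{lem:weights}(iv) shows that $|c_5c_6|\ge1$. So $R|c_5|>1$ and $R|c_6|>1$. In \eqref{eq:balance} at body $5$, one term has norm $T$ and the right side has smaller norm. Thus $\sigma_{i5}\ge T$ for some $i\in B$, and Lemma~\ref{lem:weights}(iii) gives $\ip{\bar\ee_i}{\bar\ee_5}=0$. This means that $\bar\ee_i=\bar\ee_6$. In the same way $\bar\ee_j=\bar\ee_5$ for some $j\in B$. Then $\ip{\bar\y_i}{\bar\y_j}=0$, which contradicts Lemma~\ref{lem:four-zero} whether or not $i=j$.
\end{proof}

\subsubsection{The case $|B|\ge5$}
The next lemma is the one that uses the admissibility of $V$.

\begin{lemma}\label{lem:case3}
It is impossible that $|B|\ge5$ and $\bar\rho_{ij}\ne0$ for all distinct $i,j\in B$.
\end{lemma}
\begin{proof}
We have $|D_{ij}|=T^{-2}$ for distinct $i,j\in B$. If $|B|=6$, this contradicts \eqref{eq:inertia}, since $u\ne0$.

Let $|B|=5$, and write $o(1)$ for any element of $\KK$ of absolute value less than one. By \eqref{eq:inertia} and \eqref{eq:z},
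\[
m_6h_6=\tfrac23u+o(1),\qquad m_6z_6=m_6V_6-u+o(1).
\]
So $|h_6|=|z_6|=1$ by \eqref{eq:admissible}. Equation \eqref{eq:E3} gives
\begin{equation}\label{eq:outside}
\|m_6D_{i6}\hat\y_6-\hat\vv\|\le T^{-2},\qquad i\in B.
\end{equation}

Suppose that $\|\hat\vv\|\le T^{-2}$. Since $|h_6|=1$, some $|D_{i6}|$ is at least one, so $\|\hat\y_6\|\le T^{-2}$. Then $|z_6|\le R^2\|\hat\vv\|\,\|\hat\y_6\|\le T^{-1}$, a contradiction.

Suppose that $\|\hat\vv\|>T^{-2}$. Then \eqref{eq:outside} gives $D_{i6}=D_{16}(1+o(1))$ for all $i\in B$. Since $|h_6|=1$, all these numbers have absolute value one. By \eqref{eq:E1} and \eqref{eq:E2}, $|s_{i6}|\le1$ for all $i$, including $i=6$. Pairing \eqref{eq:E3} at bodies $1$ and $6$ with $\y_6$, we obtain
\[
z_6=m_6D_{16}s_{66}+o(1),\qquad
z_6=D_{16}\sum_{i\in B}m_is_{i6}+o(1)=-m_6D_{16}s_{66}+o(1).
\]
Adding these gives $|z_6|<1$, again a contradiction.
\end{proof}

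\begin{lemma}\label{lem:case4}
It is impossible that $|B|\ge5$ and $\bar\rho_{ij}=0$ for some distinct $i,j\in B$.
\end{lemma}
\begin{proof}
We are in the rank two case, and the largest weight exceeds $T$ by Lemma~\ref{lem:weights}(ii). Let $H$ be the graph on the six bodies whose edges are the pairs of largest weight. Divide the numbers $m_im_jc_ic_jD_{ij}$ by one of largest absolute value, and let $\xi_{ij}=\xi_{ji}$ be their reductions. Then $\xi_{ij}\ne0$ exactly on the edges of $H$, and \eqref{eq:balance} gives
\begin{equation}\label{eq:stress}
\sum_{j\ne i}\xi_{ij}\bar\ee_j=0,\qquad i=1,\dots,6.
\end{equation}
In particular, no vertex of $H$ has degree one.

Every edge $ij$ of $H$ satisfies $\ip{\bar\ee_i}{\bar\ee_j}=0$. For $i,j\in B$ this is Lemma~\ref{lem:weights}(ii). For an edge $i6$ with $6\notin B$, it then follows by pairing \eqref{eq:stress} at $i$ with $\bar\ee_i$.

Let $W$ be a connected component of $H$ that contains an edge. There is a line $L$ such that $\bar\ee_i\in L\cup L^\perp$ for all $i\in W$. If $L$ is not isotropic, then $W$ is bipartite, and at least two of its vertices have their direction on each of the two lines. If $L$ is isotropic, then the $\bar\ee_i$ with $i\in W$ are all equal. In that case $W$ is not a triangle, since by \eqref{eq:stress} any two of its three nonzero numbers $\xi_{ij}$ would have sum zero. So $|W|\ge4$ in both cases. The set
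\[
C=\{j\in B:\bar\y_j\notin L\cup L^\perp\}
\]
is disjoint from $W$, and therefore has at most two elements.

Suppose first that $|B|=5$ and $6\notin W$. Then $|C|\le1$. If $L$ is isotropic, this contradicts Proposition~\ref{prop:patterns}(i). Otherwise one of the lines $L$, $L^\perp$ contains exactly two of the $\bar\y_i$ with $i\in B$. This contradicts Proposition~\ref{prop:patterns}(ii) or (iv).

It remains to treat the case $|B|=6$ and the case $|B|=5$, $6\in W$. We claim that every $j\in C$ is free. In the second case, take an edge $i6$ of $H$. If $R|c_6|\le1$, orthogonality would give $|s_{i6}|<1$, and then $\sigma_{i6}\le1$ by Lemma~\ref{lem:weights}(iv). So $R|c_6|>1$, and Lemma~\ref{lem:weights}(iii) gives $\sigma_{j6}<T$. In both cases $\sigma_{ij}=T$ for $i\in B\setminus C$. Hence at most one term of \eqref{eq:balance} at $j$ has norm greater than $T$, namely the term of the other element of $C$. A single such term cannot cancel, so there is none. Thus $\bar\rho_{ij}\ne0$ for all $i\in B\setminus\{j\}$. Multiplying \eqref{eq:E3} at $j$ by $\theta$ and reducing gives \eqref{eq:free}, which proves the claim.

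By Proposition~\ref{prop:patterns}(i), $L$ is not isotropic. Let $n_1\le n_2$ be the numbers of vectors $\bar\y_i$, $i\in B$, on the two lines $L$ and $L^\perp$. Then $n_2\ge2$ and $n_1\ge1$, and $n_1\ge2$ if $|B|=6$. The possible pairs $(n_1,n_2)$ are
\[
\begin{array}{c|ccc}
&|C|=0&|C|=1&|C|=2\\\hline
|B|=5&(1,4),\ (2,3)&(1,3),\ (2,2)&(1,2)\\
|B|=6&(2,4),\ (3,3)&(2,3)&(2,2).
\end{array}
\]
After exchanging $L$ and $L^\perp$ if necessary, the first column is excluded by Proposition~\ref{prop:patterns}(ii), and the other two by Proposition~\ref{prop:patterns}(iii).
\end{proof}

Proposition~\ref{prop:small} and Lemmas~\ref{lem:case1}--\ref{lem:case4} cover all possibilities, so \eqref{eq:pole} cannot hold. We have proved the following.

\begin{proposition}[No Points at Infinity]\label{prop:location}
If $m$ is independent and $V$ is admissible, then every point of $X(m,V)$ over $\KK$ satisfies $|\rho_{ij}|\le1$ for all $i\ne j$.
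\end{proposition}

\subsection{Generic finiteness}
\begin{theorem}[Independent Masses]\label{thm:independent}
Six positive masses that are algebraically independent over $\QQ$ have only finitely many similarity classes of non-planar central configurations.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:values} and~\ref{prop:param}, there are finitely many admissible vectors $V$ such that the inverse distances of every normalized non-planar central configuration extend to a point of one of the varieties $X(m,V)$. By Proposition~\ref{prop:location} and Lemma~\ref{lem:puiseux}, each $\rho_{ij}$ takes finitely many values on each of these varieties. So only finitely many distance vectors occur.
\end{proof}

\begin{theorem}[Generic Finiteness]\label{thm:generic}
There is a nonzero real polynomial $P$ in six variables with the following property. For all positive masses with $P(m_1,\dots,m_6)\ne0$, the Newtonian six-body problem has only finitely many similarity classes of non-planar central configurations, and in particular of spatial ones.
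\end{theorem}
\begin{proof}
Consider the pairs $(m,r)$ in which $r$ is the distance vector of a normalized non-planar central configuration with masses $m$. By Lemma~\ref{lem:real}(i), they form a semi-algebraic set, and the set $Z$ of masses with infinitely many such $r$ is semi-algebraic. By Theorem~\ref{thm:independent}, $Z$ contains no independent vector, so its interior is empty. Lemma~\ref{lem:real}(ii) provides $P$.
\end{proof}

\begin{corollary}[Uniform Bound]\label{cor:bound}
For the masses of Theorems~\ref{thm:independent} and~\ref{thm:generic}, there are at most $4\cdot7^{32}$ similarity classes of spatial central configurations.
\end{corollary}
\begin{proof}
Let $Y\subset(\RR^3)^6\times\RR^{15}$ be defined by the equations of degree four
\[
\rho_{ij}^2\,(\x_i-\x_j)\cdot(\x_i-\x_j)=1,\qquad\sum_{j\ne i}m_j(\rho_{ij}^3-1)(\x_j-\x_i)=0.
\]
The points of $Y$ at which $\x$ is spatial and all $\rho_{ij}$ are positive form an open subset. It is a finite disjoint union of orbits of the isometry group of $\RR^3$, one for each similarity class. Each orbit is closed, hence also open in $Y$, so it contains a connected component of $Y$. The bound follows from Lemma~\ref{lem:real}(iii) with $k=4$ and $N=33$.
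\end{proof}

\section{Conclusions}\label{sec:conclusion}
We have shown that six bodies with generic positive masses have finitely many spatial central configurations. The proof combines a parametrization by matrices of rank at most two with six constants obtained from the incidence set. Together they reduce the behaviour at infinity to a short list of strata, each of which can be excluded by hand.

The result has three limits. The polynomial $P$ is not explicit, and we do not prove finiteness for every choice of positive masses. Planar configurations of six bodies lead to matrices of rank three and are not covered. The same is true of spatial configurations of seven bodies. Proposition~\ref{prop:values}, however, holds with the same proof for any number of bodies in any dimension. Its equations can therefore be added to the systems used in \cite{HJ,JL,CC}, and may help in these larger cases.

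\end{document}
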